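\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[margin=29mm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}\numberwithin{table}{section}
\newcommand{\eps}{\varepsilon}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}\newcommand{\PP}{\mathbb P}
\newcommand{\be}{\mathbf e}\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}\newcommand{\cJ}{\mathcal J}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\mult}{mult}
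\DeclareMathOperator{\conv}{conv}
\begin{document}
\title[Sharp bounds for polarised varieties]{Sharp volume and birationality bounds\\ for polarised $\varepsilon$-lc varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $X$ be a complex projective $\eps$-log canonical variety of dimension $d\ge2$, and let $H$ be an integral nef and big Weil divisor with $H-K_X$ pseudo-effective. We prove that $H^d\ge c_d\,\eps^{(2d-1)2^{d-1}+1}$ and that $|mH|$ is birational for every $m\ge C_d\,\eps^{-2^d}$. With no condition on $H-K_X$, the pseudo-effective threshold of $H$ is at most $C_d\,\eps^{-(2^d-1)}$. All three exponents are optimal in every dimension. For surfaces they are seven, four and three, and no log Calabi--Yau boundary is needed.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The ground field is $\C$, and $0<\eps\le1$.

A \emph{polarised $\eps$-lc variety} $(X,H)$ is a projective $\eps$-lc variety with an integral nef and big $\Q$-Cartier Weil divisor. Birkar \cite[Theorem 1.1]{Birkar} proved that if $H-K_X$ is pseudo-effective, then $|mH|$ is birational for some $m$ depending only on $\dim X$ and $\eps$. In particular the volume of $H$ is bounded away from zero. His theorem does not say how these bounds depend on $\eps$.

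For $\eps$-lc log Calabi--Yau surface pairs, Bie \cite[Theorem 1.4]{Bie} obtained
\[
 H^2\ge c\,\eps^9/(1+\log_2(1/\eps)).
\]
He asked whether the true order is $\eps^7$, and whether any polynomial bound holds for surfaces under Birkar's hypothesis alone \cite[Section 10.4]{Bie}. We answer both questions by finding the exact order in $\eps$, under Birkar's hypothesis, in every dimension. Put
\[
 v_d=(2d-1)2^{d-1}+1.
\]

\subsection{Main results}
Let $d\ge2$. The positive constants $c_d$ and $C_d$ below depend only on $d$. Unlike those of \cite{Bie}, they are not made explicit. Table~\ref{tab:main} lists the exponents.

\begin{table}[htbp]\centering\small
\caption{The optimal exponents.}\label{tab:main}
\begin{tabular}{@{}lllrrr@{}}\toprule
Invariant & Hypothesis on $H-K_X$ & Order & $d=2$ & $d=3$ & $d=4$\\\midrule
$H^d$ & pseudo-effective & $\eps^{v_d}$ & $7$ & $21$ & $57$\\
Birationality & pseudo-effective & $\eps^{-2^d}$ & $4$ & $8$ & $16$\\
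$\tau(X,H)$ & none & $\eps^{-(2^d-1)}$ & $3$ & $7$ & $15$\\\bottomrule
\end{tabular}
\end{table}

\begin{theorem}[Sharp volume bound]\label{main}
Let $(X,H)$ be a polarised $\eps$-lc variety of dimension $d$ with $H-K_X$ pseudo-effective. Then
\[
 H^d\ge c_d\,\eps^{v_d}.
\]
\end{theorem}

\begin{theorem}[Sharp effective birationality]\label{main-bir}
In the situation of Theorem~\ref{main}, let $m\ge C_d\,\eps^{-2^d}$ be an integer and $N$ an integral pseudo-effective divisor. Then $|mH+N|$ and $|K_X+mH+N|$ define birational maps.
\end{theorem}

Write $\tau(X,H)$ for the least $t\ge0$ such that $K_X+tH$ is pseudo-effective.

\begin{theorem}[Sharp pseudo-effective threshold]\label{main-tau}
Every polarised $\eps$-lc variety of dimension $d$ satisfies
\[
 \tau(X,H)\le C_d\,\eps^{-(2^d-1)}.
\]
If $H-K_X$ is pseudo-effective, then $H^0(X,K_X+kH)\ne0$ for some positive integer $k\le C_d\,\eps^{-(2^d-1)}$.
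\end{theorem}

None of the exponents can be improved: in each dimension one family of weighted projective spaces attains all three orders (Theorem~\ref{example}).

\begin{corollary}[Log Calabi--Yau pairs]\label{main-cy}
Let $(X,B)$ be a projective $\eps$-lc pair of dimension $d$, with real coefficients, such that $-(K_X+B)$ is pseudo-effective. The conclusions of Theorems~\ref{main} and \ref{main-bir} hold for every integral nef and big $H$. In particular $H^2\ge c_2\,\eps^7$ on every $\eps$-lc log Calabi--Yau surface pair.
\end{corollary}

\subsection{Ideas of the proofs}
On a weighted projective space such bounds come from the geometry of numbers. If the weights are too large or too unequal, Minkowski's theorem produces a toric divisor of log discrepancy less than $\eps$. We make this argument work on an arbitrary variety.

The weights are replaced by the reciprocals of the successive minima of the projective cone over $(X,H)$. Let $\lambda_0\le\dots\le\lambda_d$ be these minima, truncated at one, and put $r_j=\lambda_j/\lambda_0$. Up to constants we prove
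\[
 r_j\le\eps^{-j}r_1\cdots r_{j-1}\quad(1\le j\le d),
 \qquad \lambda_0^{-1}\le\eps^{-d}r_1\cdots r_{d-1}.
\]
The integrality of $H$ enters through the cone: it ensures that the cone has no multiple fibres over divisors of $X$.

The lattice is the value group of a valuation of full rank refining an lc place. Proposition~\ref{initial} shows that functions of bounded degree already have values of full rank. Proposition~\ref{lifting} then shows that each lattice vector close to the ray of the lc place is realised, up to a bounded multiple, by a divisorial valuation of small log discrepancy. Closeness is measured by an Okounkov body and does not depend on a resolution. The volume of that body is known, so Minkowski's theorem applies without any loss in the exponent. The lc places themselves come from gaps between successive minima, by connectedness and subadjunction.

\subsection{Earlier work and organisation}
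The closest work is \cite{Bie}. Besides the bound above, it gives the sharp order $\eps^7$ for log Calabi--Yau surfaces of Picard number one, birationality in order $\eps^{-11/2}$ up to a logarithm, and $\tau\le18\eps^{-3}$ for all surfaces. Thus the threshold bound in Theorem~\ref{main-tau} is known for $d=2$. Inserting the quadratic anticanonical bound of \cite{BieFano} into the argument of \cite{Bie} gives the orders $\eps^8$ and $\eps^{-5}$ for log Calabi--Yau surfaces.

In higher dimension, Bie, Du and Yu \cite{BDY}, building on Jiao \cite{Jiao}, prove a sharp \emph{upper} bound of order $\eps^{-(2^d-d-1)}$ for anticanonical volumes of $\eps$-lc Fano varieties, and a sharp log canonical threshold estimate of order $\eps^{2^d-1}$ on varieties of Fano type. One version of their paper also treats polynomial effective birationality and lower volume bounds. We use none of these results, nor the boundedness of Fano varieties or of complements. In particular we obtain another proof of Birkar's theorem.

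Several ideas are borrowed. The inequalities for the $r_j$ are modelled on Averkov's product--sum inequalities for lattice simplices \cite{Averkov}; see \cite{Zou,Liu} for toric extensions. Successive minima of line bundles are due to Ambro and Ito \cite{AI}. The fibration attached to a gap follows \cite{EKL,Nakamaye,HK}, and the use of connectedness on its fibres is close to Jiang's method \cite{Jiang}. Diophantine approximation of valuations on a fixed model appears in \cite{LX}. The cones in Section~\ref{approx-sec} belong to the skeleton of a volume form, as in \cite{MN}. Our examples combine the Sylvester-type weights of Ambro \cite{AmbroLct} with a pair of coprime weights as in \cite[Theorem 10.2]{Bie}.

Section~\ref{prelim-sec} collects the tools. Sections~\ref{initial-sec} and \ref{approx-sec} prove the approximation theorem for lc places. Section~\ref{cone-sec} studies the cone, Section~\ref{proof-sec} proves the main theorems, and Section~\ref{sharp-sec} shows that they are sharp.

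\section{Preliminaries}\label{prelim-sec}

\subsection{Conventions and standard results}
We follow \cite{KM}, and \cite{Laz} for multiplier ideals $\cJ(D)$. Divisors called nef, big or pseudo-effective are $\Q$-Cartier. We write $a\ll b$ if $a\le Cb$ with $C$ depending only on the dimension, and $a\asymp b$ if $a\ll b\ll a$. Any further dependence is stated. We put $H^0(G)=H^0(\lfloor G\rfloor)$ and regard it as a space of rational functions. Pullbacks of divisors often keep their names.

An \emph{integral valuation} is a valuation $w=q\ord_E$, where $E$ is a prime divisor over the variety and $q\in\Z_{>0}$. For a sub-pair $(F,\Lambda)$, the log discrepancy $A_\Lambda(w)$ is homogeneous in $w$. For a nonzero rational top form $\omega$ put $A_\omega=A_{-\dv\omega}$. This function is independent of the model, and is unchanged when $\omega$ and $w$ are extended to a finite extension of the function field.

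A \emph{$\Q$-function} is an element of $\C(F)^*\otimes\Q$. A sub-pair is \emph{Calabi--Yau} if $K_F+\Lambda\sim_\Q0$. In that case, for each $\omega$ there is a $\Q$-function $h$ with
\begin{equation}\label{h}
 \dv h=-(\dv\omega+\Lambda),\qquad A_\Lambda(w)=A_\omega(w)+w(h).
\end{equation}
For a big $\Q$-divisor $G$ and a $\Q$-function $f$, define
\[
 \|f\|_G=\inf\{a\in\Q_{>0}: D+\dv f\ge0\text{ for some }0\le D\sim_\Q aG\}.
\]
This is a seminorm on $\C(F)^*\otimes\Q$, invariant under birational pullback. Adding a constant to a nonconstant rational function does not change it. If $a>\|f\|_G$ is rational, some power $f^l$ is a quotient of two elements of $H^0(laG)$.

We use Kawamata--Viehweg vanishing and the connectedness theorem \cite[Theorem 5.48]{KM}: on a log resolution of a pair with effective boundary, the union of the components of crepant coefficient at least one is connected near every fibre. From convex geometry we use Minkowski's first theorem and the inequalities of Rogers--Shephard and Mahler \cite{GL}.

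A subvariety $F\subset W$ is an \emph{exceptional centre} of $(W,D)$ if, near the generic point of $F$, the pair is lc with exactly one lc place $E_0$, and $E_0$ has centre $F$. Suppose that $W$ and $F$ are smooth and projective and $D\ge0$. On a log resolution, adjunction gives $\phi:E_0\to F$ and $K_{E_0}+\Delta=\phi^*((K_W+D)|_F)$. For a smooth model $\sigma:F'\to F$ put
\[
 B_{F'}=\sum_P(1-c_P)P,\qquad
 c_P=\inf\{A_\Delta(Q)/e:\ \ord_Q|_{\C(F)}=e\ord_P,\ e>0\},
\]
where $Q$ runs over prime divisors over $E_0$. Kawamata's \emph{subadjunction theorem} says that
\begin{equation}\label{subadj}
 M_{F'}=\sigma^*((K_W+D)|_F)-K_{F'}-B_{F'}
\end{equation}
is nef on all sufficiently high models; see \cite[Theorem 2 and the proof of Theorem 1]{Kawamata} and \cite[Theorem 0.2]{AmbroBP}.

Also $B_F\ge0$. Indeed, near its generic point, a prime divisor $P\subset F$ is cut out by a smooth divisor $\tilde P$ of $W$. By connectedness for $(W,D+\tilde P)$, the divisor $E_0$ meets another component of coefficient at least one over that point. The intersection does not dominate $F$, so $c_P\le1$.

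\subsection{Sumsets and Okounkov bodies}
Write $S^{[l]}$ for the $l$-fold sumset of $S$, and $M_S$ for the group generated by $S$. For a space $U$ of functions, $U^l$ is the span of the $l$-fold products. The next lemma is a form of Freiman's lemma; compare \cite{MR}.

\begin{lemma}\label{sumset}
\begin{enumerate}[label=(\roman*)]
\item A finite set $S$ of affine dimension $r$ in a real vector space satisfies $\#S^{[l]}\ge l^r\,\#S/(r+1)!$ for all $l\ge1$.
\item If $0\in S\subset\Z^n$ spans $\R^n$, then $[\Z^n:M_S]\,\#S\le(n+1)!\vol(\conv S)$.
\item If a finite-dimensional space $U\ni1$ of rational functions generates a field of transcendence degree $r$, then $\dim U^l\ge l^r\dim U/(r+1)!$.
\end{enumerate}
\end{lemma}
\begin{proof}
We prove $\#S^{[l]}\ge(\#S-r)\binom{l+r-1}r$, which implies (i). This is clear if $\#S=r+1$. Otherwise some vertex $v$ of $\conv S$ lies in the affine span of $S\setminus\{v\}$. It lies beyond a facet of $\conv(S\setminus\{v\})$, and that facet contains $r$ affinely independent points of $S$. The sums of $l$ terms taken from these points and $v$, with $v$ occurring, give $\binom{l+r-1}r$ points outside $(S\setminus\{v\})^{[l]}$. Induct on $\#S$.

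For (ii), let $l\to\infty$ in $S^{[l]}\subset M_S\cap l\conv S$. For (iii), apply (i) to the values of $U$ under a flag valuation at a general point of the image of the map defined by $U$.
\end{proof}

\begin{lemma}\label{okounkov}
Let $G$ be a big $\Q$-divisor on a smooth projective $n$-fold, and $\nu$ a valuation with value group $\Z^n$ and residue field $\C$. Let $0\in S\subset\nu(H^0(eG)\setminus0)$ span $\R^n$, with $\#S\ge\gamma\vol G$. Put $P=\conv(S\cup-S)$. With constants depending on $n,e,\gamma$,
\[
 [\Z^n:M_S]\ll1,\qquad \#S\asymp\vol P\asymp\vol G,\qquad \nu(f)\in C\|f\|_G\,P
\]
for every $\Q$-function $f$.
\end{lemma}
\begin{proof}
The closure $\Delta$ of $\bigcup_l\frac1l\nu(H^0(lG)\setminus0)$ is a convex body of volume $\vol G/n!$ \cite{KK,LM}. We have $S\subset e\Delta$, hence $P\subset e(\Delta-\Delta)$, and $\vol(\Delta-\Delta)\ll\vol\Delta$. Lemma~\ref{sumset}(ii) now gives the first two assertions. The nested symmetric bodies $P\subset e(\Delta-\Delta)$ have comparable volumes, so $\Delta-\Delta\subset CP$. Finally $\nu(f)\in\|f\|_G(\Delta-\Delta)$.
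\end{proof}

\subsection{Successive minima}
Let $L$ be nef and big on a normal projective $n$-fold $Y$. For a smooth point $x$, let $B_t(x)$ be the intersection of the supports of all effective $D\sim_\Q L$ with $\mult_xD>t$. It is the base locus of a single linear system of multiples of such divisors. For very general $x$ put
\[
 \mu_j=\inf\{t:\dim_xB_t(x)>j\},\qquad 0\le j\le n-1.
\]
These are the successive minima of Ambro and Ito, in increasing order. They do not depend on $x$, and by \cite[Theorem 0.3]{AI}
\begin{equation}\label{AI}
 \mu_0\cdots\mu_{n-1}\le L^n\le n!\,\mu_0\cdots\mu_{n-1}.
\end{equation}
If $Z$ is a component of $B_t(x)$ through the very general point $x$, every effective $D\sim_\Q L$ satisfies
\begin{equation}\label{diff}
 \mult_ZD\ge\mult_xD-t.
\end{equation}
This is the differentiation lemma of \cite{EKL}. A section of $qL$ of order $p$ at $x$ moves with $x$. Its derivatives of order less than $p-qt$ in the parameter $x$ vanish on $Z$. These derivatives compute the multiplicity along the family of the $Z$, because that family dominates $Y$.

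\begin{lemma}\label{gap}
Suppose $\mu_j>2\mu_{j-1}$. There is a dominant rational map $Y\dashrightarrow T$ whose very general fibre has irreducible closure $Z$ of dimension $j$, such that $L^j\cdot Z\ll\mu_0\cdots\mu_{j-1}$. Moreover $Z$ is an exceptional centre of $(Y,D_0)$ for some effective $D_0\sim_\Q aL$ with $a\ll1/\mu_j$.
\end{lemma}
\begin{proof}
Choose $t$ with $\mu_{j-1}<t<2t<\mu_j$, and a $j$-dimensional component $Z\ni x$ of $B_t(x)$. It is also a component of $B_{2t}(x)$. For very general $x'\in Z$, \eqref{diff} gives $B_t(x')\subset B_{2t}(x)$. The point $x'$ is very general in $Y$, so $\dim_{x'}B_t(x')=j$, and $B_t(x')=Z$ near $x'$. Thus a very general point determines a unique $Z$. The resulting rational map to the Hilbert scheme has the $Z$ as its general fibres.

For $i\ge j$ choose $s_i\in(2t,\mu_i)$ with $s_i\ge\mu_i/2$. Let $D_i\sim_\Q L$ come from a general member of a system defining $B_{s_i}(x)$. Then $\mult_ZD_i\ge s_i/2$ by \eqref{diff}. Intersect $D_{n-1},\dots,D_j$ in this order, each time discarding the components that do not contain $Z$. The intersections are proper, since $\dim_xB_{s_i}(x)\le i$. As $L$ is nef, we get $(L^j\cdot Z)\prod_{i\ge j}(s_i/2)\le L^n$. Now use \eqref{AI}.

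Finally, $Z$ is a component of $B_{s_j}(x)$, and the corresponding system has normalised multiplicity at least $\mu_j/4$ along $Z$. Average many general members and scale to the log canonical threshold at the generic point of $Z$. This gives a divisor in the class $aL$, with $a\le4n/\mu_j$, whose non-klt locus there is $Z$. Since $L$ is big and $Z$ passes through a very general point, tie-breaking \cite[Section 8.7]{Kollar} makes the lc place unique with an arbitrarily small change in $a$.
\end{proof}

\begin{lemma}\label{generation}
Suppose that $L$ is integral. Let $x$ be very general, $0\le D\sim_\Q aL$, and let $k>a+(n+1)/\mu_0$ be an integer. Each germ in $\cJ(D)_x$ agrees modulo $\mathfrak m_x^2$ with a section of $K_Y+kL$ that lies in $\cJ(D)$ on the smooth locus. Here $D$ may depend on $x$.
\end{lemma}
\begin{proof}
Take a rational $t<\mu_0$ with $k>a+(n+1)/t$. Then $x$ is isolated in $B_t(x)$. Averaging general members gives $D'\sim_\Q\frac{n+1}tL$ such that $\cJ(D+D')\subset\mathfrak m_x^2$ and $\cJ(D+D')=\cJ(D)$ in a punctured neighbourhood of $x$. On a log resolution $p:W\to Y$ put
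\[
 \mathcal G(D)=p_*\mathcal O_W(K_W+\lceil p^*(kL-D)\rceil)\subset\mathcal O_Y(K_Y+kL).
\]
Vanishing gives $H^1(\mathcal G(D+D'))=0$. So $H^0(\mathcal G(D))$ surjects onto the summand of $\mathcal G(D)/\mathcal G(D+D')$ supported at $x$.
\end{proof}

\section{Initial forms at a log canonical place}\label{initial-sec}
In this section and the next, $F$ is a smooth projective variety of dimension $n\ge1$ with function field $K$. We fix a sub-lc Calabi--Yau sub-pair $(F,\Lambda)$ and an lc place $E$ of it.

\begin{definition}\label{frame}
A \emph{$\gamma$-frame} for $(F,\Lambda)$ consists of an effective big $\Q$-divisor $G$ and a subspace $1\in V\subset H^0(G)$ such that
\begin{enumerate}[label=(\roman*)]
\item $V$ contains a transcendence basis of $K$, and $\dim V\ge\gamma\vol G$;
\item $\dv(dv_1\wedge\dots\wedge dv_n)+\Lambda+G\ge0$ for all algebraically independent $v_1,\dots,v_n\in V$.
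\end{enumerate}
\end{definition}

Fix a $\gamma$-frame and write $\|f\|=\|f\|_G$. Note that $\vol G\ge1$. In these two sections constants may also depend on $\gamma$. We abbreviate $dy_1\wedge\dots\wedge dy_r$ to $dy$. The Leibniz rule gives
\begin{equation}\label{leibniz}
 \dv(dy)+\Lambda+neG\ge0\qquad\text{for independent }y_1,\dots,y_n\in V^e.
\end{equation}

Let $\bar K$ be the fraction field of the graded ring of $K$ with respect to $\ord_E$. If $z$ is a uniformiser, then $\bar K=\C(E)(\bar z)$. We write $\bar f\in\bar K$ for the initial form of $f$. For a finite-dimensional $U\subset K$, the span $\bar U$ of its initial forms has the same dimension as $U$.

\begin{proposition}\label{initial}
For some $e\ll1$, the space $\overline{V^e}$ contains a transcendence basis of $\bar K$.
\end{proposition}

We need initial forms of top forms. Write $\omega=z^a\frac{dz}z\wedge\eta$, with $\eta$ regular along $E$ and $\eta|_E\ne0$, and put $\bar\omega=\bar z^a\frac{d\bar z}{\bar z}\wedge\eta|_E$. If $\bar y_1,\dots,\bar y_n$ are algebraically independent, taking the residue of $\bigwedge dy_i/y_i$ shows that the initial form of $f\,dy$ is $\bar f\,d\bar y$. So $\bar\omega$ is intrinsic and is compatible with finite extensions of $K$.

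If $h$ is as in \eqref{h}, then
\begin{equation}\label{initial-lc}
 A_{\bar\omega}(w)+w(\bar h)\ge0\qquad\text{for every divisorial valuation $w$ of }\bar K.
\end{equation}
Indeed, $\ord_Eh=-a$ because $E$ is an lc place. On a log resolution with crepant boundary $\Lambda'$, the left side is therefore the log discrepancy function of $E\times\PP^1$ with boundary $(\Lambda'-E)|_E\times\PP^1+E\times\{0,\infty\}$. This sub-pair is sub-lc.

Let $r(e)$ be the transcendence degree of the field generated by $\overline{V^e}$. It is nondecreasing, and equals $n$ for large $e$ because $K$ is finite over $\C(V)$.

\begin{lemma}\label{plateau}
Let $e'\le e''$ and $\rho$ be positive integers with $r(e')=r(e'')<n=r(\rho e'')$. Then $e''\le C(n,\gamma,\rho)\,e'$.
\end{lemma}
\begin{proof}
Constants in this proof may depend on $\rho$. Put $r=r(e')$ and $c=n-r$. Choose $y_1,\dots,y_r\in V^{e'}$ and $z_1,\dots,z_c\in V^{\rho e''}$ whose initial forms are a transcendence basis of $\bar K$. Choose $x_1,\dots,x_c\in V$ with $\omega=dy\wedge dx\ne0$. Put $u=\omega/(dy\wedge dz)$, and take $h$ as in \eqref{h}. By \eqref{leibniz},
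\begin{equation}\label{hu}
 \|h\|\le ne',\qquad\|u\|\le n\rho e''.
\end{equation}
Let $\kappa$ be the algebraic closure of $\C(\bar y)$ in $\bar K$. It contains $\overline{V^{e''}}$. Let $\Gamma$ be a sufficiently high smooth projective model of the geometric generic fibre of $\bar K/\kappa$. It has dimension $c$, and its ground field is isomorphic to $\C$. The form $\bar\omega$ induces $\omega_\Gamma=\bar u\,d\bar z$ on $\Gamma$, with the same log discrepancies at divisors horizontal over $\kappa$.

\emph{Step 1: $\omega_\Gamma$ has a negative log discrepancy.} Put $K_1=\C(y,x_1,\dots,x_{c-1})$. Algebraically dependent elements have dependent initial forms, also relative to a subfield. Hence $\bar K_1$ has transcendence degree $n-1$, and some element of $K_1[x_c]$ has initial form transcendental over $\bar K_1$. Factor this polynomial over a finite extension of $K_1$, and extend $\ord_E$ accordingly. One linear factor $x_c-a$ has transcendental initial form $\xi$.

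Choose $t_1,\dots,t_{n-1}\in K_1$ with independent initial forms. Then $\omega=g\,dt\wedge d(x_c-a)$ with $g\in K_1$, so $\bar\omega=\bar g\,d\bar t\wedge d\xi$. This form has a double pole along the divisor $\xi=\infty$ of $\bar K_1(\xi)$. Extend that valuation to the graded field of our finite extension of $K$, and restrict it to $\bar K$. The result is trivial on $\kappa$ and has negative log discrepancy.

\emph{Step 2: degrees on $\Gamma$.} Let $\cA$ be the pullback of a hyperplane under $(1:\bar z_1:\dots:\bar z_c)$. For $f\in K^*$ let $\cB_f$ be the pullback of a point under $\bar f:\Gamma\to\PP^1$, and put $\deg\bar f=\cB_f\cdot\cA^{c-1}$. We claim that
\begin{equation}\label{degrees}
 \cA^c\ll1,\qquad\deg\bar f\ll\|f\|/e''.
\end{equation}
Write $U_l=H^0(lG)$. Since $(\overline{V^{e''}})^l\subset\kappa\cap\bar U_{le''}$, we have
\[
 \dim_\kappa(\kappa\bar U_{le''})\cdot\dim_\C(\overline{V^{e''}})^l\le\dim_\C U_{2le''}.
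\]
By two applications of Lemma~\ref{sumset}(iii), the second factor is $\gg l^r(e'')^n\vol G$. Therefore
\begin{equation}\label{growth}
 \dim_\kappa(\kappa\bar U_{le''})\ll l^c\qquad\text{for large }l.
\end{equation}
Let $0\ne f\in U_{be''}$ with $b\in\Z_{>0}$. Let $\mathcal V\subset\kappa\bar U_{(1+\rho)be''}$ be the $\kappa$-span of the $\bar f^i\bar z^\alpha$ with $i\in\{0,1\}$ and $|\alpha|\le b$. It is a free subsystem of $|\cB_f+b\cA|$. As $G$ is big, some $\bar U_{l_0}$ contains a basis $\{\beta_i\}$ of $\bar K$ over $\kappa(\mathcal V)$. The space $\bigoplus_i\beta_i\mathcal V^l$ has dimension asymptotic to $(\cB_f+b\cA)^c\,l^c/c!$. By \eqref{growth}, $(\cB_f+b\cA)^c\ll b^c$. Hence $\cA^c\ll1$ and $\deg\bar f\ll b$. For general $f$, write a power of $f$ as a quotient of two sections. This proves \eqref{degrees}.

\emph{Step 3: a bounded family.} By \eqref{hu} and \eqref{degrees}, the image $\Sigma\subset\PP^{c+1}$ of $(1:\bar z_1:\dots:\bar z_c:\bar u)$ is a hypersurface of degree at most $(\cA+\cB_u)^c=\cA^c+c\deg\bar u\ll1$. The form $\bar u\,d\bar z$ is defined on $\Sigma$ by the ambient coordinates. These data lie in a bounded family. Resolving in families, we obtain a log resolution $\Sigma'$ of the divisor of the form, with a very ample $\cA'$ such that $C\cA-\cA'$ is linearly equivalent to an effective divisor for some $C\ll1$.

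By Step 1, the form has a pole of order at least two along a prime divisor of $\Sigma'$. Let $Q\subset\Gamma$ be a prime divisor dominating it. Then $A_{\omega_\Gamma}(Q)\le-1$ and $Q\cdot\cA'^{c-1}\ge1$. As $\cB_f,\cA,\cA'$ are nef,
\[
 |\ord_Q\bar f|\le\cB_f\cdot\cA'^{c-1}\ll\deg\bar f\ll\|f\|/e''.
\]
Apply this to a power of $h$. By \eqref{initial-lc} and \eqref{hu}, $1\le\ord_Q\bar h\ll e'/e''$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{initial}]
Let $e_i$ be the least $e\ge1$ with $r(e)\ge i$, so $e_0=1$. Suppose that $e_n\le\rho e_{i+1}$ and $e_i<e_{i+1}$. Lemma~\ref{plateau} applies to $e'=e_i$, $e''=e_{i+1}-1$ and $2\rho$. It bounds $e_n/e_i$ in terms of $n,\gamma,\rho$. Descending induction on $i$ gives $e_n\ll1$.
\end{proof}

\section{Diophantine approximation of log canonical places}\label{approx-sec}
We keep the notation of Section~\ref{initial-sec} and put $\be=(1,0,\dots,0)\in\Z^n$.

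\begin{proposition}[Lifting lattice vectors]\label{lifting}
There are a valuation $\nu:K^*\to\Z^n$, composite with $\ord_E$ and with $\langle\be,\nu(f)\rangle=\ord_Ef$, a finite set $0\in S\subset\Z^n$ spanning $\R^n$, and functions $f_u$ $(u\in S)$ with $\nu(f_u)=u$ and $\|f_u\|\ll1$, having the following properties. Put $P=\conv(S\cup-S)$ and $|\xi|=\max_{u\in S}|\langle\xi,u\rangle|$.
\begin{enumerate}[label=(\roman*)]
\item $\#S\asymp\vol P\asymp\vol G$, and $|\ord_Ef|\ll|\be|\,\|f\|$ for all $f$.
\item Let $\cF$ be a finite set of $\Q$-functions. Let $0\ne\xi\in\Z^n$ and $t\ge0$ satisfy $|\xi-t\be|\le\delta$, where $0<\delta\le\delta_0(n,\gamma)$. There are an integral valuation $w$ and a positive integer $q\ll1$ with
\begin{gather*}
 A_\Lambda(w)\ll\delta,\qquad w(f_u)=q\langle\xi,u\rangle\quad(u\in S),\\
 |w(f)-qt\ord_Ef|\ll\delta\|f\|\quad(f\in\cF).
\end{gather*}
\end{enumerate}
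\end{proposition}
\begin{proof}
\emph{Step 1: the valuation.} By Proposition~\ref{initial}, there are $e\ll1$ and $y_1,\dots,y_n\in V^e$ with independent initial forms. The Laurent monomials in the $y_i$ of order zero along $E$ form a lattice of rank $n-1$. A basis of it restricts to a transcendence basis of $\C(E)$. Extend the lexicographic monomial valuation in this basis to $\C(E)$, and compose with $\ord_E$. We obtain a valuation $\nu$ with value group $\Z^n$ and residue field $\C$, such that the $\nu(y_i)$ are linearly independent.

Put $S=\nu(V^e\setminus0)$ and choose $f_u\in V^e$, with $f_0=1$. Then $\#S=\dim V^e\ge\gamma\vol G$, and Lemma~\ref{okounkov} gives (i).

Let $\omega$ be the wedge product of $df_u/f_u$ for $n$ linearly independent $u\in S$. Then $A_\omega(E)=0$. The $\Q$-function $h$ of \eqref{h} satisfies $\ord_Eh=0$, and $\|h\|\ll1$ by \eqref{leibniz}. Add $h$ and all $f_u$ to $\cF$. Take a smooth projective model on which the divisors of all $f\in\cF$ are supported on a simple normal crossing divisor $\Sigma$.

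\emph{Step 2: good points.} Let $p$ lie on $n$ branches of $\Sigma$. For $f$ with divisor supported on $\Sigma$, let $o_p(f)\in\Q^n$ be the vector of its orders along these branches. Call $p$ \emph{good} if there is a linear automorphism $\iota_p$ of $\Q^n$ with $\iota_po_p(f_u)=u$ for all $u\in S$. In that case put
\[
 \nu_p=\iota_po_p,\qquad \sigma_p=\{\eta\in\R^n:\langle\eta,m_{p,i}\rangle\ge0\text{ for }1\le i\le n\},
\]
where the $m_{p,i}$ are the images under $\iota_p$ of the standard basis. Each $\eta\in\sigma_p$ defines a monomial valuation $w_{p,\eta}$ at $p$, with weights $\langle\eta,m_{p,i}\rangle$. It satisfies $w_{p,\eta}(f)=\langle\eta,\nu_p(f)\rangle$ for $f\in\cF$. Also $A_\omega(w_{p,\eta})=0$, since $\omega$ has logarithmic poles with nonzero residue at $p$.

Any ordering of the branches defines a flag valuation $\nu'$ extending $o_p$. Apply Lemma~\ref{okounkov} to $\nu'$ and $\iota_p^{-1}S$. We get
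\begin{equation}\label{good}
 q_p:=[\iota_p\Z^n:M_S]\ll1,\qquad \iota_p\nu'(f)\in C\|f\|P\quad\text{for every }f.
\end{equation}
These constants are the same at all good points.

The centre $p_0$ of $\nu$ is good. Indeed, each $u=\nu(f_u)$ is the combination, with coefficients $o_{p_0}(f_u)$, of the values of the local equations of the branches. As $S$ spans, there are $n$ branches. Moreover $\nu_{p_0}=\nu$ on $\cF$, and $\be\in\sigma_{p_0}$.

Choose $\xi_0$ in the interior of $\sigma_{p_0}$, on no rational linear hyperplane, with $|\xi_0-t\be|\le\delta$. Put $\xi_s=(1-s)\xi_0+s\xi$, so that $|\xi-\xi_s|\le2\delta$ for $0\le s\le1$. By the choice of $\xi_0$,
\begin{equation}\label{generic}
 s<1,\quad 0\ne m\in\Q^n,\quad\langle\xi_s,m\rangle=0\quad\Longrightarrow\quad\langle\xi,m\rangle\ne0.
\end{equation}
In particular, for $s<1$ the point $\xi_s$ lies on at most one rational hyperplane.

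\emph{Step 3: crossing a wall.} Suppose that the segment leaves the cone $\sigma_p$ of a good point at a time $s<1$. Order the branches so that it leaves through $m^\perp$, where $m=m_{p,n}$. Let $\Gamma\ni p$ be the curve stratum on the first $n-1$ branches. We construct a good point $p'\in\Gamma$ whose cone the segment enters.

Lemma~\ref{sumset}(ii) and part (i) give $\#S^{[l]}\ll l^n\#S$. So we can fix $l\ll1$ with
\begin{equation}\label{l}
 \#S^{[l]}<l^{n+1}\#S/(2n+1)!.
\end{equation}
Let $g$ be a quotient of two products of $l$ functions $f_u$, with $o_p(g)=0$. We claim that $g|_\Gamma$ is constant. Otherwise $\iota_p\nu'(g-g(p))=bm$ with $b\ge1$. Since $\|g-g(p)\|\ll1$, \eqref{good} gives $q_pm\in CP\cap\Z^n$. Then
\[
 |\langle\xi,q_pm\rangle|=|\langle\xi-\xi_s,q_pm\rangle|\le2C\delta<1
\]
if $\delta_0$ is small. The left side is an integer, so it vanishes. This contradicts \eqref{generic} and proves the claim.

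Some Laurent monomial $g_0$ in the $f_u$ has $\nu_p(g_0)=q_pm$. It restricts to a nonzero function on $\Gamma$ vanishing at $p$. Let $p'$ be a pole of $g_0|_\Gamma$. It lies on the first $n-1$ branches and on one more. Consider
\[
 S'=\{(o_p(f_u),o_{p'}(f_u)):u\in S\}\subset\Z^{2n}.
\]
By the claim, the first projection is injective on $S'^{[l]}$. By \eqref{l} and Lemma~\ref{sumset}(i), $S'$ has dimension $n$. Thus $o_{p'}(f_u)=\theta\,o_p(f_u)$ for a linear map $\theta$. This map preserves the first $n-1$ coordinates. By the choice of $p'$, it sends the last basis vector to a negative multiple of itself. Hence $p'$ is good, with $\iota_{p'}=\iota_p\theta^{-1}$.

The vector $m_{p',n}$ is a negative multiple of $m$, and $m_{p',i}\equiv m_{p,i}$ modulo $\Q m$ for $i<n$. So the segment enters $\sigma_{p'}$ at time $s$, and $w_{p,\xi_s}=w_{p',\xi_s}$.

\emph{Step 4: conclusion.} There are finitely many good points, and their cones are convex. After finitely many crossings we reach a good point $p$ with $\xi\in\sigma_p$. Put $q=q_p$ and $w=q\,w_{p,\xi}$. Its weights are nonnegative integers, not all zero, so $w$ is integral. Clearly $w(f_u)=q\langle\xi,u\rangle$.

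For $f\in\cF$, the value of $f$ along the lifted path is continuous and piecewise linear in $s$. Its slopes $\langle\xi-\xi_0,\nu_p(f)\rangle$ are $O(\delta\|f\|)$ by \eqref{good}. Its initial value is $t\ord_Ef+O(\delta\|f\|)$. This proves the estimate for $w(f)$. Taking $f=h$ gives $A_\Lambda(w)=w(h)\ll\delta$.
\end{proof}

\begin{corollary}[Dirichlet approximation]\label{dirichlet}
Let $\cF$ be a finite set of $\Q$-functions and $0<\delta\le1$. There are an integral valuation $w$ with $A_\Lambda(w)\le\delta$ and a number $t\ge0$ such that, for all $f\in\cF$,
\[
 |w(f)-t\ord_Ef|\le\delta\|f\|,\qquad
 |w(f)|+t|\ord_Ef|\ll\delta^{1-n}\vol(G)\,\|f\|.
\]
\end{corollary}
\begin{proof}
Put $\delta'=\delta/C$ with $C$ a large constant. The unit ball $P^\circ$ of $|\cdot|$ is polar to $P$, so $\vol P^\circ\gg1/\vol G$ by Mahler's inequality. The symmetric body $\delta'P^\circ+[-R,R]\,\be/|\be|$ has volume at least $R\,\delta'^{\,n-1}\vol P^\circ$. For some $R\ll\delta^{1-n}\vol G$ it therefore contains a nonzero lattice point $\xi$. After a change of sign, $|\xi-t'\be|\le\delta'$ with $0\le t'|\be|\le R$. Apply Proposition~\ref{lifting} and put $t=qt'$.
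\end{proof}

\section{The cone over a polarised variety}\label{cone-sec}
Let $(X,H)$ be as in Theorem~\ref{main}. From now on constants depend only on $d$.

\subsection{The cone and its boundary}
Choose $r$ with $rH$ Cartier. Let $\pi:Y\to X$ be the normalisation of $\PP(\mathcal O_X\oplus\mathcal O_X(rH))$ in the degree $r$ cover which, over the smooth locus of $X$, is $\PP(\mathcal O_X\oplus\mathcal O_X(H))$. Thus $\pi$ is equidimensional and is a $\PP^1$-bundle outside codimension two. It has disjoint $\Q$-Cartier sections $X_0,X_\infty$, and $\C(Y)=\C(X)(\zeta)$ with
\[
 \dv\zeta=X_0+\pi^*H-X_\infty,\qquad K_Y+X_0+X_\infty=\pi^*K_X.
\]
The divisor $L=X_\infty$ restricts to $H$ on $X_\infty\cong X$. So $L$ is nef and big, with $L^{d+1}=H^d$. Let $\mu_0\le\dots\le\mu_d$ be its successive minima, and put
\[
 \lambda_j=\min\{\mu_j,1\},\qquad r_j=\lambda_j/\lambda_0.
\]
Decomposing top forms by their degree in $\zeta$ gives
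\begin{equation}\label{decomposition}
 H^0(Y,K_Y+kL)=\bigoplus_{i=1}^{k-1}H^0(X,K_X+iH).
\end{equation}
Let $k_0$ be the least positive integer with $|K_X+k_0H|\ne\varnothing$, and fix a member $J$. Lemma~\ref{generation} with $D=0$ gives
\begin{equation}\label{k0}
 k_0\ll1/\lambda_0.
\end{equation}
As $H$ is nef and big, there is an effective $B\sim_\Q k_0H$ such that $(X,B)$ is $\eps/2$-lc. Put
\[
 \Lambda_X=B-J,\qquad\Lambda=X_0+X_\infty+\pi^*\Lambda_X.
\]
Both define Calabi--Yau sub-pairs, and $(Y,\Lambda)$ is crepant birational to the product of $(X,\Lambda_X)$ with $(\PP^1,0+\infty)$. Hence $(Y,\Lambda)$ is sub-lc, and every prime divisor over $Y$ other than $X_0$ and $X_\infty$ has log discrepancy at least $\eps/2$.

Let $\chi$ be a $\Q$-function with divisor $X_0+\pi^*B/k_0-X_\infty$. It is $\zeta$ times a $\Q$-function on $X$, and $\|\chi\|_L\le1$. Since $H-K_X$ is pseudo-effective, we may fix an effective $N_0\sim_\Q2H-K_X$. Put
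\[
 R=\pi^*(J+N_0)+(k_0+2)X_0\sim_\Q(k_0+2)L,\qquad R_1=\pi^*N_0+3X_0\sim_\Q L-K_Y.
\]
Note that $\Lambda+R\ge X_\infty$.

Call $j\in\{1,\dots,d\}$ a \emph{gap} if $\lambda_j>2\lambda_{j-1}$. Then $\mu_i=\lambda_i$ for $i<j$, and Lemma~\ref{gap} applies. Take a log resolution $W\to Y$ of the divisors above, on which the map of that lemma is a morphism to a smooth $T$. Let $F$ be a very general fibre, $Z\subset Y$ its image, and $D_0\sim_\Q aL$ the divisor of the lemma. Subtracting a multiple of $X_\infty=L$, we may assume that $D_0$ does not contain $X_\infty$. We also allow the case $j=d+1$, meaning $F=W$ and $D_0=0$.

Let $\Lambda_F$ be the restriction to $F$ of the crepant pullback $\Lambda_W$. Then $(F,\Lambda_F)$ is a log smooth, sub-lc Calabi--Yau sub-pair. Its components of coefficient one are the disjoint components cut out by $X_0$ and $X_\infty$. Therefore every integral valuation $w$ of $F$ satisfies
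\begin{equation}\label{alternative}
 A_{\Lambda_F}(w)\ge\eps/2\qquad\text{or}\qquad|w(\chi|_F)|\ge1.
\end{equation}

\subsection{Frames on the cone and on its fibres}
\begin{proposition}\label{frames}
If $j$ is a gap or $j=d+1$, then $(F,\Lambda_F)$ has a $\gamma$-frame $(V_F,G_F)$ with $\gamma\gg1$ and $G_F\sim_\Q\ell L|_F$, where $1\le\ell\asymp1/\lambda_0$. The same holds for $(F,\Lambda_F+\dv g)$ whenever $\|g\|_{L|_F}\ll1/\lambda_0$.
\end{proposition}
\begin{proof}
Take $k=\lceil C/\lambda_0\rceil$, with $C$ large enough for the uses of Lemma~\ref{generation} below. Before choosing $F$, fix $J'\in|K_Y+kL|$ and put
\[
 V=H^0(Y,J'),\qquad G=R+2(d+1)(J'+R_1).
\]
Then $G\sim_\Q\ell'L$ with $\ell'\asymp1/\lambda_0$. For $v\in V$ the poles of $dv$ are bounded by $2J'$. So Definition~\ref{frame}(ii) holds on $Y$, and by pullback on $W$. Let $V_F$ be the restriction of $V$ to $F$. By Lemma~\ref{generation}, it contains a transcendence basis.

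\emph{The dimension of $V_F$.} Put $k_1=\lceil1/\lambda_0\rceil$ and $M=\lfloor k_1^j(L^j\cdot F)/(j+2)^j\rfloor$. Take general points $x_1,\dots,x_M\in F$. Since $L$ is nef and $F$ is not in its augmented base locus, the restricted volume of $L$ on $F$ is $L^j\cdot F$ \cite[Corollary 2.17]{ELMNP}. Counting conditions gives an effective $D_1\sim_\Q k_1L$, not containing $F$, with $\mult_{x_i}(D_1|_F)\ge j+1$ for all $i$.

The pair $(Y,D_0+D_1)$ is not lc at $x_i$. This is clear for $j=d+1$. For a gap, the lc place $E_0$ of $D_0$ is smooth over $x_i$. So $D_1|_{E_0}$ has multiplicity at least $j+1$ along a fibre of codimension $j$, and adjunction applies. For small $\eta>0$, the divisor $(1-\eta)D_0+D_1$ is thus non-klt at each $x_i$, but klt at the generic point of $F$. Apply Lemma~\ref{generation} at a further very general point of $F$. It gives a nonzero element of $V_F$ vanishing at all the $x_i$. Hence
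\[
 \dim V_F\ge M+1\gg\lambda_0^{-j}\,L^j\cdot F.
\]

\emph{Jacobians on $F$.} Put $c=d+1-j$, and let $t_1,\dots,t_c$ be local coordinates on $T$ centred at the image of $F$. Near a general point of $F$, the ideal $\cJ(D_0)$ is the ideal of $F$ if $c>0$. By Lemma~\ref{generation} there are $z_1,\dots,z_c\in V$ vanishing on $F$ with $\Delta=\det(\partial z_i/\partial t_{i'})|_F\ne0$. The conormal bundle of $F$ is free on the $dt_i$, so the entries of this determinant lie in $H^0(G|_F)$. Thus
\[
 G_F:=(c+1)G|_F+\dv\Delta\ge G|_F.
\]
For $v_1,\dots,v_j\in V$ we have $dv\wedge dz=\Delta\,dv\wedge dt$ along $F$. Restricting the inequality on $W$ gives $\dv(dv|_F)+\Lambda_F+G_F\ge0$ whenever $dv|_F\ne0$. So $(V_F,G_F)$ is a frame as required.

For the last assertion, add to $G_F$ an effective $D\sim_\Q bL|_F$ with $b\ll1/\lambda_0$ and $D+\dv g\ge0$.
\end{proof}

\subsection{Log canonical places from a gap}
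\begin{lemma}\label{connected}
Let $j$ be a gap. Put $R_0=R$ if $a\ge k_0$, and $R_0=0$ otherwise. On any log resolution, the lc place $E_0$ of $D_0$ over $Z$ is joined to $X_\infty$ by a chain of divisors of crepant coefficient at least one for $(Y,\Lambda+D_0+R_0)$.
\end{lemma}
\begin{proof}
Suppose $a\ge k_0$. Then $\Lambda+D_0+R_0\ge X_\infty+D_0$. Since $L^j\cdot Z>0$, the variety $Z$ meets $X_\infty$. Apply the connectedness theorem to $(Y,X_\infty+D_0)$ over a common point.

Suppose $a<k_0$. Put $\Lambda^0=X_\infty-(k_0-1)X_0-\pi^*J\le\Lambda$. Then $-\Lambda^0\sim K_Y+k_0L$. By \eqref{decomposition} and the minimality of $k_0$, this divisor has no sections. Let $\Theta$ be the crepant pullback of $\Lambda^0+D_0$ to the resolution $W'$. Write $\lfloor\Theta\rfloor=N^+-N^-$, with $N^\pm$ effective and without common components. The divisor $-(K_{W'}+\Theta)\sim_\Q(k_0-a)L$ is nef and big. By vanishing, the map
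\[
 H^0(W',N^-)\longrightarrow H^0(N^+,N^-|_{N^+})
\]
is surjective. If $N^+$ were disconnected, we would get a nonzero section of $N^-$ vanishing on the connected component that contains $X_\infty$. It would push forward to a section of $-\Lambda^0$. So $N^+$ is connected, and it contains both $E_0$ and $X_\infty$.
\end{proof}

\begin{proposition}\label{places}
Let $j$ be a gap.
\begin{enumerate}[label=(\roman*)]
\item There is a $\Q$-function $g$ on $F$ with $\|g\|_{L|_F}\ll1/\lambda_j$ such that $(F,\Lambda_F+\dv g)$ is sub-lc and has an lc place.
\item There is a $\Q$-function $g$ on $X$ with $\|g\|_H\ll1/\lambda_j$ such that $(X,\Lambda_X+\dv g)$ is sub-lc and has an lc place.
\end{enumerate}
\end{proposition}
\begin{proof}
For (i) it is enough to find an effective $D\sim_\Q bL|_F$, with $b\ll1/\lambda_j$, and a prime divisor $P$ over $F$ with $A_{\Lambda_F}(P)\le\ord_PD$. Indeed, if $A_{\Lambda_F}(P)=0$, take $g=1$. Otherwise, since $L|_F$ is nef and big, there is an effective $D'\sim_\Q D$ with $\ord_PD'\le\frac12\ord_PD$. The log canonical threshold $\theta$ of $D-D'$ is then at most two, and we take $\dv g=\theta(D-D')$. The same reduction applies to (ii). Note that $D_0+R_0\sim_\Q a'L$ with $a'\le4a\ll1/\lambda_j$.

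By Lemma~\ref{connected}, $X_\infty$ meets another divisor of coefficient at least one on a log resolution. By adjunction, $(X,\Lambda_X+(D_0+R_0)|_{X_\infty})$ is not sub-klt. This proves (ii).

Likewise $E_0$ meets another such divisor, along some prime divisor $Q\subset E_0$. Since $F$ is an exceptional centre, $Q$ does not dominate $F$. So $\ord_Q$ restricts to a positive multiple of $\ord_P$ for a prime divisor $P$ on a high model $\sigma:F'\to F$. Apply \eqref{subadj} to $W$ and the pullback of $D_0$, using $K_W|_F\sim K_F$. By the definition of $B_{F'}$ and the choice of $Q$,
\begin{equation}\label{coefficient}
 \operatorname{coeff}_P\bigl(B_{F'}+\sigma^*(\Lambda_F+R_0|_F)\bigr)\ge1.
\end{equation}
Put $B^*=B_{F'}+K_{F'/F}\sim_\Q a\sigma^*L-M_{F'}$. Then $-B^*$ is nef over $F$ and $\sigma_*B^*=B_F\ge0$. The negativity lemma gives $B^*\ge0$. Choose an effective $M^*\sim_\Q M_{F'}+\sigma^*L$. The divisor $B^*+M^*+\sigma^*(R_0|_F)$ is the pullback of an effective $D\sim_\Q(a'+1)L|_F$. By \eqref{coefficient}, $A_{\Lambda_F}(P)\le\ord_PD$.
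\end{proof}

\section{Proofs of the main theorems}\label{proof-sec}
We keep the notation of Section~\ref{cone-sec}.

\subsection{A generically finite system}
\begin{proposition}\label{finite}
There is an effective $D\sim_\Q bH$ with $b\ll1/(\eps\lambda_0)$ such that $H^0(X,D)$ contains a transcendence basis of $\C(X)$. In particular $H^d\gg(\eps\lambda_0)^d$.
\end{proposition}
\begin{proof}
Apply Proposition~\ref{lifting} to $(W,\Lambda_W)$, the frame of Proposition~\ref{frames}, $E=X_\infty$ and $\cF=\{\chi\}$. Put $\delta=\eps/C$ with $C$ large.

Suppose that $0\ne\xi\in\Z^{d+1}$ and $|\xi-t\be|\le\delta$. We may assume $t\ge0$. The lifted valuation has $A_\Lambda(w)<\eps/2$, so it is a multiple of $\ord_{X_0}$ or of $\ord_{X_\infty}$. The first case is impossible, as $w(\chi)\le-qt+O(\delta)<1$. In the second case the values $w(f_u)$ show that $\xi\in\Z\be$.

Thus every nonzero vector of $\Z^{d+1}/\Z\be$ has quotient norm greater than $\delta$. The dual lattice is $\Z^{d+1}\cap\be^\perp$, and the dual unit ball is $P_0=P\cap\be^\perp$. By Mahler's transference theorem, $\rho P_0$ contains $d$ independent lattice points, where $\rho=d!/\delta$.

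For an integer $l\ge\rho$ put $T_l=(S^{[l]}-S^{[l]})\cap\be^\perp\subset2lP_0$. The first coordinate takes at most $3l|\be|$ values on $S^{[l]}$. Also $\#S\asymp\vol P\gg|\be|\vol P_0$. By Lemma~\ref{sumset}(i),
\[
 \#T_l\ge\#S^{[l]}/(3l|\be|)\gg l^d\vol P_0.
\]
Suppose that $T_l$ does not span $\be^\perp$, and take a lattice point $u\in\rho P_0$ outside its span. The sets $T_l+iu$ with $0\le i\le l/\rho$ are disjoint and lie in $3lP_0$. That body has $O(l^d\vol P_0)$ lattice points, by Lemma~\ref{sumset}(ii). Hence $l\ll\rho$.

So $T_l$ spans $\be^\perp$ for some $l\ll1/\eps$. The corresponding Laurent monomials in the $f_u$ give functions $g_1,\dots,g_d$ with $\|g_i\|_L\ll1/(\eps\lambda_0)$ and with independent values $\nu(g_i)\in\be^\perp$. They restrict to algebraically independent functions on $X_\infty\cong X$. Take an effective divisor in $bL$, with $b\ll1/(\eps\lambda_0)$, which bounds the poles of all the $g_i$. Remove its component along $X_\infty=L$, and restrict it to $X_\infty$. This is the required $D$, and $\vol D\ge1$.
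\end{proof}

\subsection{Inequalities between the successive minima}
\begin{proposition}\label{recursion}
We have
\begin{align}
 r_j&\ll\eps^{-j}r_1\cdots r_{j-1}\qquad(1\le j\le d),\label{rec1}\\
 \lambda_0^{-1}&\ll\eps^{-d}r_1\cdots r_{d-1}.\label{rec2}
\end{align}
\end{proposition}
\begin{proof}
If $j$ is not a gap, then $r_j\le2r_{j-1}$ and \eqref{rec1} holds. If $j$ is a gap, take $g$ from Proposition~\ref{places}(i). By Proposition~\ref{frames} and Lemma~\ref{gap}, $(F,\Lambda_F+\dv g)$ has a frame with
\[
 \vol G_F\ll\lambda_0^{-j}\lambda_0\cdots\lambda_{j-1}=r_1\cdots r_{j-1}.
\]
Both $g$ and $\chi|_F$ have $G_F$-seminorm $\ll1/r_j$. Corollary~\ref{dirichlet}, with $\delta=\eps/4$, gives an integral valuation $w$ such that
\[
 A_{\Lambda_F}(w)-w(g)\le\eps/4,\qquad
 |w(g)|+|w(\chi|_F)|\ll\eps^{1-j}r_1\cdots r_{j-1}/r_j.
\]
By \eqref{alternative}, $w(g)\ge\eps/4$ or $|w(\chi|_F)|\ge1$. Either case gives \eqref{rec1}.

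If $\lambda_d=1$, then \eqref{rec2} is \eqref{rec1} for $j=d$. So assume $\lambda_d<1$. Then \eqref{AI} gives $H^d\ll\lambda_0^{d+1}r_1\cdots r_d$. If there is no gap, Proposition~\ref{finite} gives $(\eps\lambda_0)^d\ll\lambda_0^{d+1}$, which implies \eqref{rec2}.

Otherwise let $j$ be the last gap, so that $\lambda_j\asymp\lambda_d$. Take $g$ from Proposition~\ref{places}(ii) and pull it back to $Y$. As $L\sim\pi^*H+X_0$, we have $\|g\|_L\le\|g\|_H$. The sub-lc sub-pair $(W,\Lambda_W+\dv g)$ has a frame $(V,G)$ with
\[
 \vol G\ll r_1\cdots r_d,\qquad \|\chi\|_G\le1/\ell,\qquad\|g\|_G\le\alpha:=C/r_d.
\]
Put $\delta=\eps/(4+4\alpha)\asymp\eps$, and choose a rational $\beta$ with $2\delta\alpha<\beta\le3\delta\alpha$.

Let $E_1$ be an lc place of $(X,\Lambda_X+\dv g)$. Then $\ord_{E_1}g=A_{\Lambda_X}(E_1)>0$. Every monomial extension of $\ord_{E_1}$ to $\C(X)(\zeta)$, with any rational value on $\zeta$, defines an lc place of $\Lambda+\dv g$. So there is an lc place $E$ with $\ord_Eg=\beta\ord_E\chi>0$. Apply Corollary~\ref{dirichlet} to $E$, and put $s=t\ord_E\chi\ge0$. We obtain
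\begin{gather*}
 A_\Lambda(w)\le\delta+w(g),\qquad|w(\chi)-s|\le\delta,\qquad|w(g)-\beta s|\le\delta\alpha,\\
 s\ll\eps^{-d}\lambda_0\,r_1\cdots r_d.
\end{gather*}
If $w$ were a multiple of $\ord_{X_0}$ or $\ord_{X_\infty}$, then $|w(\chi)|\ge1$ and $w(g)=0$. This would give $s\ge1/2$ and $\beta\le2\delta\alpha$, contrary to the choice of $\beta$. Hence
\[
 \eps/2\le A_\Lambda(w)\le\delta+\delta\alpha+\beta s=\eps/4+\beta s.
\]
It follows that $\alpha s\gg1$. With the bound for $s$, this is \eqref{rec2}.
\end{proof}

\subsection{Completion of the proofs}
Induction on $j$ in \eqref{rec1}, followed by \eqref{rec2}, gives
\begin{equation}\label{solved}
 r_j\ll\eps^{-(2^j-1)},\qquad r_1\cdots r_{j-1}\ll\eps^{-(2^j-j-1)},\qquad\lambda_0^{-1}\ll\eps^{-(2^d-1)}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{main}]
By \eqref{AI}, \eqref{rec2} and $r_d\ge r_{d-1}$,
\[
 H^d\ge\lambda_0^{d+1}r_1\cdots r_d\gg\eps^{d(d+1)}(r_1\cdots r_{d-2})^{-d}\,r_{d-1}^{-(d-1)}.
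\]
Now insert \eqref{solved}. The resulting exponent of $\eps$ is
\[
 d(d+1)+d(2^{d-1}-d)+(d-1)(2^{d-1}-1)=v_d.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main-bir}]
Take $D\sim_\Q bH$ from Proposition~\ref{finite}. By \eqref{solved}, $b\ll\eps^{-2^d}$. Let $m>2db+1$, and let $M$ be $mH+N$ or $K_X+mH+N$. Then $M-K_X-2dbH$ is big. Write it as the sum of an ample $\Q$-divisor and an effective $\Q$-divisor $D'$.

Let $x\ne x'$ be smooth points outside $D$ and $D'$ at which $H^0(D)$ supplies local coordinates. Let $D_x\sim_\Q dbH$ be $d$ times the average of many general members through $x$, and define $D_{x'}$ in the same way. Then $x$ and $x'$ are isolated points of the non-klt locus of $(X,D_x+D_{x'}+D')$. By vanishing, as in Lemma~\ref{generation}, the sections of $M$ separate them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main-tau}]
The second assertion follows from \eqref{k0} and \eqref{solved}. For the first, we use the usual reduction to a Mori fibre space. Assume $\tau=\tau(X,H)>0$ and pass to a small $\Q$-factorialisation. Choose an effective $\Delta\sim_\R\tau H$ with $(X,\Delta)$ $\eps/2$-lc. As $\Delta$ is big, \cite{BCHM} gives a minimal model $X'$ on which $K_{X'}+\Delta'$ is semiample. This divisor is not big, so it defines a fibration of positive relative dimension.

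Run a $K_{X'}$-MMP over the base. It is crepant for $K_{X'}+\Delta'$ and ends with a Mori fibre space. A general fibre $F$ is an $\eps/2$-lc Fano variety. The transform of $H$ restricts to an integral divisor $H_F$ with $-K_F\equiv\tau H_F$. If $F$ is a curve, then $\tau\le2$. Otherwise apply the second assertion to $(F,H_F)$. It gives $k\ll\eps^{-(2^d-1)}$ with $K_F+kH_F$ effective, and so $\tau\le k$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{main-cy}]
A small $\Q$-factorialisation of $X$ is $\eps$-lc and has pseudo-effective anticanonical divisor. Apply Theorems~\ref{main} and \ref{main-bir} to it.
\end{proof}

\section{Sharpness and further questions}\label{sharp-sec}
\subsection{One family for the three exponents}
For an integer $q\ge2$ put $u_1=q$, $u_{i+1}=u_i(u_i+1)$ and $U=u_d$. Then $U$ is even, $U\asymp q^{2^{d-1}}$, and
\begin{equation}\label{sylvester}
 U=q\prod_{i<d}(u_i+1),\qquad\sum_{i<d}\frac1{u_i+1}+\frac1U=\frac1q.
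\end{equation}
Define $a=(a_1,\dots,a_{d+1})$ by
\[
 a_i=\frac{2U^2}{u_i+1}\quad(i<d),\qquad a_d=U-1,\qquad a_{d+1}=U+1.
\]

\begin{theorem}\label{example}
Let $X=\PP(a_1,\dots,a_{d+1})$, $H=\mathcal O_X(1)$ and $\eps=1/(q+1)$. Then $X$ is an $\eps$-lc Fano variety, and
\[
 H^d\asymp\eps^{v_d},\qquad\tau(X,H)=2U^2/q\asymp\eps^{-(2^d-1)}.
\]
The system $|mH|$ is not generically finite for any $m<U(U-1)/2\asymp\eps^{-2^d}$.
\end{theorem}
\begin{proof}
The numbers $U-1$, $U+1$ and $2U^2$ are pairwise coprime, so $X$ is well formed. By \eqref{sylvester},
\[
 \sum a_i=2U^2/q,\qquad\prod a_i=(U^2-1)(2U^2)^{d-1}q/U\asymp q^{v_d}.
\]
This gives the formulas for $\tau$ and for $H^d=1/\prod a_i$.

It suffices to bound the log discrepancies of toric divisors. These correspond to nonzero classes in $\Z^{d+1}/\Z a$. Write a representative as $\xi=\frac s{2U^2}a+\eta$ with $\min_i\eta_i=0$. Its log discrepancy is $A=\sum\eta_i$. Suppose $A<1/(q+1)$. The integer $s_0=q\sum\xi_i$ equals $s+qA$, so $s_0=\lceil s\rceil$. The integers $(u_i+1)\xi_i$ for $i<d$, and $U(\xi_d+\xi_{d+1})$, are at least $s$, hence at least $s_0$. By \eqref{sylvester} and $\sum\xi_i=s_0/q$, they all equal $s_0$. Thus $\eta_d+\eta_{d+1}=qA/U$, and
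\[
 |(U+1)\xi_d-(U-1)\xi_{d+1}|=|(U+1)\eta_d-(U-1)\eta_{d+1}|\le(U+1)qA/U<1.
\]
So $(\xi_d,\xi_{d+1})=k(U-1,U+1)$ for an integer $k$. Then $s_0=2U^2k$ and $\xi=ka$, a contradiction.

Finally, $\xi=(a+(0,\dots,0,1,-1))/U$ is integral and not proportional to $a$. If $v,v'$ are exponent vectors of monomials of degree $m$, then
\[
 U|\langle\xi,v-v'\rangle|=|(v_d-v_{d+1})-(v'_d-v'_{d+1})|\le2m/(U-1).
\]
For $m<U(U-1)/2$ the integer $\langle\xi,v-v'\rangle$ must vanish. So $|mH|$ contracts the orbits of the one-parameter subgroup defined by $\xi$.
\end{proof}

\subsection{Further questions}
Our results determine the dependence on $\eps$ but not the dependence on $d$. An explicit form of Step 3 of Lemma~\ref{plateau} would make $c_d$ and $C_d$ explicit. Their best possible size is a separate question.

The examples concern arbitrary polarisations, and special ones can behave better. For weak Fano surfaces and $H=-K_X$ the optimal volume exponent is two \cite{BieFano}. We do not determine the corresponding exponent in higher dimension.

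\end{document}
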